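\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[plainpages=false]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Question}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\N{\mathbb N}
\def\K{\mathbb K}
\def\PP{\mathbb P}
\def\OO{\mathcal O}
\def\T{\mathcal T}
\def\RR{\mathcal R}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Der}{Der}

\begin{document}

\title{K\"ahler-Einstein metrics and K-stability of smooth Fano hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every smooth hypersurface of dimension $n$ and degree $d$ is K-stable, and so carries a K\"ahler-Einstein metric, if $Cn^{1/3}(\log n)^{2/3}\le d\le n/2-C\log n$, or if its Fano index is less than $n/(C\log n)$. Here $C$ is an absolute constant. Asymptotically this is half of all Fano degrees. The main tool is an upper bound for the expected order of vanishing of a valuation in terms of osculating lines, which comes from a Wronskian at the generic point. It gives an asymptotically sharp lower bound for the stability threshold of hypersurfaces of degree at most $n/3$.
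\end{abstract}

\tableofcontents

\section{Introduction}

Let $X\subset\PP^{n+1}$ be a smooth complex hypersurface of dimension $n\ge2$ and degree $d$, with hyperplane class $H$. It is Fano when its index $r=n+2-d$ is positive. A K-stable Fano manifold has a K\"ahler-Einstein metric, by Chen-Donaldson-Sun \cite{CDS} (see also \cite{Ti15}). Chen-Sun-Wang \cite{CSW} obtained this metric as the limit of the K\"ahler-Ricci flow. To use these theorems one has to verify K-stability, and hypersurfaces are the basic test case. A long-standing conjecture says that $X$ is K-stable whenever $3\le d\le n+1$; see the survey \cite{Xu}.

The conjecture holds for the Fermat hypersurface \cite{Ti00,AGP}, hence for a general $X$ by openness \cite{Do,Od}. Results valid for \emph{every} smooth $X$ have concerned the two ends of the range of degrees. In low degree, cubic threefolds and fourfolds are treated in \cite{LX,Liu} by the moduli method (see also \cite{SS}), and quartics are the subject of the recent preprint \cite{LiuXu}. In high degree, index one is due to Fujita \cite{Fu} and index two to Abban-Zhuang \cite{AZ1}. The only result known to us that covers a growing number of degrees in a given dimension is the following.

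\begin{thm}[Abban-Zhuang \cite{AZ2}]\label{thm-AZ}
If $r\ge3$ and $n\ge r^3$, then $X$ is K-stable.
\end{thm}

This accounts for about $n^{1/3}$ of the $n-1$ degrees in the conjecture. Our main theorem accounts for $(\frac12-o(1))n$ of them.

\begin{thm}\label{thm-main}
There is an absolute constant $C$ such that a smooth Fano hypersurface of dimension $n$, degree $d$ and index $r$ is K-stable in each of the following cases.
\begin{enumerate}[(1)]
\item $Cn^{1/3}(\log n)^{2/3}\le d\le \frac n2-C\log n$.
\item $r<n/(C\log n)$.
\end{enumerate}
In these cases it admits a K\"ahler-Einstein metric.
\end{thm}

This does not settle the whole conjecture. The two ranges of $d$ that are left out are discussed at the end of Section~\ref{sec-stab}.

To describe the estimate behind Theorem \ref{thm-main}, let $R=\bigoplus R_m$ be the homogeneous coordinate ring of $X$. For a divisorial valuation $v$, let $A(v)$ be its log discrepancy and
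$$S(v)=\lim_{m\to\infty}\frac1{m\dim R_m}\max\Big\{\sum_s v(f_s)\ \Big|\ \{f_s\}\text{ is a basis of }R_m\Big\}$$
its expected order of vanishing. The \emph{stability threshold} is $\delta(X,H)=\inf_vA(v)/S(v)$. By \cite{FO,BJ}, $X$ is K-stable if $\delta(X,H)>r$.

\begin{thm}\label{thm-delta}
There is an absolute constant $C$ with the following properties. If $3\le d\le n/3$, then
\begin{equation}\label{eq-delta}
\delta(X,H)\ge\frac{n(n+1)}{n+d-1+\epsilon},\qquad \epsilon=C\Big(\frac{(\log d)^2}{d}+\frac{d(\log n)^2}{n}\Big).
\end{equation}
If $3\le d\le n+1$, then $\delta(X,H)\ge n/(C\log n)$.
\end{thm}

Apart from the term $\epsilon$, the bound (\ref{eq-delta}) is optimal. Indeed, suppose a hyperplane section of $X$ is a cone, as happens for the Fermat hypersurface. Then the order of vanishing at the vertex has $A/S=n(n+1)/(n+d-1)$, see \cite{AZ1}. Notice that $\epsilon\to0$ when $1\ll d\ll n/(\log n)^2$. Such precision is needed: by the identity
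\begin{equation}\label{eq-margin}
n(n+1)-r(n+d-1)=(d-1)(d-2),
\end{equation}
these hypersurfaces are stable only by a relative margin of order $d^2/n^2$.

The greatest Ricci lower bound of $X$ equals $\min\{1,\delta(X,H)/r\}$, by \cite{BBJ,CRZ}. So Theorem \ref{thm-delta} also says something about the small degrees that Theorem \ref{thm-main} misses.

\begin{cor}\label{cor-ricci}
There is an absolute constant $C$ such that every smooth hypersurface with $3\le d\le n/3$ has a K\"ahler metric $\omega\in2\pi c_1(X)$ with $Ric(\omega)\ge(1-C/n)\,\omega$.
\end{cor}

The method of \cite{AZ1,AZ2} bounds $S(v)$ using flags through the center of $v$, where the geometry of $X$ may be very special. We instead expand sections at the \emph{generic} point of $X$, where their leading terms are explicit, and use $v$ to measure the coefficients. The result is the inequality $(n+1)S(v)\le A(v)$ for projective space, plus a correction. The correction is made of the valuations of the resultants that detect lines with high contact order (Proposition \ref{prop-S}). These valuations are bounded by combining invariant theory with a B\'ezout type inequality (Proposition \ref{prop-bezout}).

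Several ingredients have earlier sources. Estimating a determinant of derivatives is the Wronskian method of Diophantine approximation. The lattice of derivations attached to $v$ is dual to Temkin's norm on differentials \cite{Te}. The sections with large order of vanishing are Pukhlikov's hypertangent divisors \cite{Pu}. Proposition \ref{prop-bezout} is a relative of the inequality of de Fernex-Ein-Musta\c t\u a \cite{dFEM}. The dimension count in Lemma \ref{lem-dim} follows ideas of \cite{HMP,AH}.

\section{Valuations and Wronskians}\label{sec-wr}

Write $X=\{F=0\}$ and $\K=\C(X)$. Fix a prime divisor over $X$, and let $v$ be its valuation, $\OO\subset\K$ the valuation ring, $t$ a uniformizer and $Z\subset X$ the center. We abbreviate $A=A(v)$. For $f\in R_m$, by $v(f)$ we mean $v(f/x_0^m)$, where $x_0$ is any linear form that does not vanish identically on $Z$.

The $n$-dimensional $\K$-vector space $\Der_\C(\K)$ contains two $\OO$-lattices
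$$B=\{\theta\mid v(\theta f)\ge v(f)\text{ for all }f\in\K\}\ \subset\ B_0=\{\theta\mid\theta(\OO_{X,Z})\subset\OO\}.$$
If $t,s_2,\dots,s_n$ are \'etale coordinates at the generic point of the divisor, then $B$ has the basis $t\partial_t,\partial_{s_2},\dots,\partial_{s_n}$. The lattice $B_0$ is the pull-back of the tangent bundle of $X$. It follows that $B_0/B$ has length $A$. Thus
$$B_0/B\simeq\bigoplus_{i=1}^n\OO/t^{a_i},\qquad a_1\ge\dots\ge a_n\ge0,\qquad a_1+\dots+a_n=A.$$
We put $\bar a_k=(a_1+\dots+a_k)/k$.

Given $\theta_1,\dots,\theta_c\in B$ and $\mu\in\N^c$, let $\theta^\mu=\theta_1^{\mu_1}\cdots\theta_c^{\mu_c}$. This defines a map $\K\otimes_\C\K\to\K$ by $\theta^\mu(a\otimes f)=a\,\theta^\mu f$. We say that $u\in\K\otimes\K$ has \emph{leading form} $p=\sum_{|\mu|=k}p_\mu\xi^\mu\in\K[\xi_1,\dots,\xi_c]$ if
$$\theta^\mu u=0\ \text{ for }|\mu|<k,\qquad \theta^\mu u=\mu!\,p_\mu\ \text{ for }|\mu|=k.$$
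Let $\mathcal I$ be the kernel of the multiplication map $\K\otimes\K\to\K$. Every $u\in\mathcal I^k$ has a leading form of degree $k$, namely its class in $\mathcal I^k/\mathcal I^{k+1}=\mathrm{Sym}^k\Omega^1_{\K/\C}$ evaluated on $\sum\xi_i\theta_i$. For such elements, leading forms are multiplicative.

For a finite family $\mathcal P$ of polynomials over $\K$, let $v(\wedge\mathcal P)$ be the least valuation of a maximal minor of its matrix of coefficients.

\begin{lem}\label{lem-wr}
Suppose the elements $u_i=\sum_sc_{is}\otimes f_s$, $1\le i\le N$, have leading forms $p_i$. Then
$$v(\wedge\{p_1,\dots,p_N\})\ge\min_{|I|=N}\Big(v\big(\det(c_{is})_{s\in I}\big)+\sum_{s\in I}v(f_s)\Big).$$
\end{lem}

\begin{proof}
Take a non-zero maximal minor, with set of exponents $M$. The $p_i$ are homogeneous, so in each degree $M$ has as many elements as there are $p_i$. The matrix $(\theta^\mu u_i/\mu!)_{i,\,\mu\in M}$ is then block triangular with respect to the degree, and its determinant is the given minor. This matrix is the product of $(c_{is})$ and $(\theta^\mu f_s/\mu!)$. Since $v(\theta^\mu f_s)\ge v(f_s)$, the claim follows from the Cauchy-Binet formula.
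\end{proof}

The first application concerns linear systems with small base locus. For $1\le c\le n$ define
$$\Theta_c=\sup\Big\{\frac1e\min_{f\in J}v(f)\ \Big|\ e\ge1,\ J\subset R_e\text{ a subspace with base locus of codimension}\ge c\text{ in }X\Big\}.$$
Clearly $\Theta_1\ge\dots\ge\Theta_n\ge0$.

\begin{prop}\label{prop-bezout}
For $1\le c\le n$ we have $\Theta_1\cdots\Theta_c\le d\,a_1\cdots a_c$. In particular $\Theta_c\le d^{1/c}A/c$.
\end{prop}

\begin{proof}
Let $J_i\subset R_{e_i}$ have base locus of codimension at least $i$. General elements $f_i\in J_i$ form a regular sequence. We must show that $\prod v(f_i)\le D\,a_1\cdots a_c$, where $D=d\prod e_i$, and we may assume that all $v(f_i)>0$. Complete the $f_i$ to a system of parameters by general linear forms $x_0,\ell_1,\dots,\ell_{n-c}$. Then $R$ is free over $\C[f,x_0,\ell]$, with a basis of $D$ homogeneous elements $g$. From now on we set $x_0=1$ and call the remaining coordinates $z_1,\dots,z_{n+1}$.

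Let $B'\subset B$ and $B_0'\subset B_0$ consist of the derivations that kill every $\ell_i$. They have rank $c$, and $B_0'/B'$ embeds in $B_0/B$. So $B_0'$ has a basis $\partial_1,\dots,\partial_c$ such that $\theta_i=t^{a_i}\partial_i$ lies in $B'$. As $B'_0$ is a direct summand of $B_0$, there are $\OO$-linear combinations $w_1,\dots,w_c$ of the elements $1\otimes z_l-z_l\otimes1$ with $\partial_iw_l=\delta_{il}$. The product $w^\mu$ has leading form $t^{\langle a,\mu\rangle}\xi^\mu$.

Expand the second tensor factor of $w^\mu$ over $\C[\ell]$ in the elements $f^\beta g$, and move the polynomials in $\ell$ to the first factor. This does not change the leading form, because the $\theta_i$ kill $\ell$. The resulting coefficients lie in $\OO$, and $v(f^\beta g)\ge\sum\beta_iv(f_i)$. So by Lemma \ref{lem-wr}, for any set $M$ of $N$ exponents, $\sum_{\mu\in M}\langle a,\mu\rangle$ is at least the sum of the $N$ smallest numbers $\sum\beta_iv(f_i)$, where each $\beta\in\N^c$ is counted $D$ times.

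For positive $b_1,\dots,b_c$, the sum of the $N$ smallest numbers $\langle b,\beta\rangle$, with each $\beta$ counted $D$ times, is asymptotic to $\frac c{c+1}N(c!\,N\,b_1\cdots b_c/D)^{1/c}$. Fix $\eta>0$, and let $M$ consist of the $N$ exponents with smallest $\sum(a_i+\eta)\mu_i$. Letting $N\to\infty$ and then $\eta\to0$ gives the inequality. The last statement follows from the inequality of arithmetic and geometric means.
\end{proof}

\section{Osculating lines and the expected order of vanishing}

From now on $3\le d\le n+1$.

\subsection{A general inequality}

Let $V=\C^{n+2}$ and write
$$F(x+\xi)=\sum_{i=0}^dF_i(x;\xi),\qquad x,\xi\in V,$$
where $F_i$ has degree $d-i$ in $x$ and degree $i$ in $\xi$. The bundle $\T=T_X(-1)$ has fibers $\T_x=\ker F_1(x;\cdot)/\C x$, and $\det\T^*=\OO_X(d-2)$.

Let $x\in X$ and $2\le j\le d$. Adding a multiple of $x$ to $\xi$ changes $F_i$ by a combination of $F_0,\dots,F_{i-1}$. So the equations $F_2=\dots=F_j=0$ define a cone $\mathcal C_j(x)\subset\T_x$. It consists of the directions of the lines that meet $X$ at $x$ with multiplicity greater than $j$. For the same reason the resultant
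$$\RR_j(x;\zeta_1,\dots,\zeta_{j-1})=\Res_\xi\Big(F_2\big(x;\textstyle\sum\xi_l\zeta_l\big),\dots,F_j\big(x;\sum\xi_l\zeta_l\big)\Big),\qquad\zeta_l\in\T_x,$$
does not depend on the lifts of the $\zeta_l$ to $V$. It has degree $j!$ in each $\zeta_l$, and a linear change of the $\zeta_l$ multiplies it by the $j!$-th power of the determinant. Its degree in $x$ is $j!\,E_j$, where
$$E_j=\sum_{i=2}^j\frac{d-i}{i}.$$
It is not identically zero on a subspace $\Lambda\subset\T_x$ exactly when $\mathcal C_j(x)\cap\Lambda$ has codimension $j-1$ in $\Lambda$.

The lines of $X$ through a general point are free \cite[II.3.11]{Ko}. So they form a family of dimension $n-d$, which is empty if $d=n+1$. Hence for general $x$ the cone $\mathcal C_d(x)$ has codimension $d-1$, and no $\RR_j$ vanishes identically.

Choose coordinates with $v(x_0)=0$. In the rest of this subsection $x=(1,z_1,\dots,z_{n+1})\in\OO^{n+2}$ is the generic point of $X$. The map $\theta\mapsto\theta x$ identifies $B_0$ with $\{\xi\in\OO^{n+2}\mid\xi_0=0,\ F_1(x;\xi)=0\}$, and so with the pull-back of $\T$. We define
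$$\Omega_j=\frac1{j!}\min_{\theta_1,\dots,\theta_{j-1}\in B}v\big(\RR_j(x;\theta_1x,\dots,\theta_{j-1}x)\big),\qquad\Omega_1=0.$$
We also introduce the weights
$$\pi_j=\frac1{j(j-1)}\quad(2\le j<d),\qquad\pi_d=\frac1{d-1},\qquad\text{so that}\quad\sum_{j=i}^d\pi_j=\frac1{i-1}.$$

\begin{prop}\label{prop-S}
$\displaystyle(n+1)S(v)\le A(v)+\sum_{j=2}^d\pi_j\Omega_j.$
\end{prop}

We will deduce this from Lemma \ref{lem-wr} and two determinant computations. The residue field of $\OO$ is infinite, so we can fix a basis $\theta_1,\dots,\theta_n$ of $B$ that realizes all the minima $\Omega_j$ at once. Put
$$q_j(\xi)=F_j\big(x;\textstyle\sum\xi_l\theta_lx\big)\in\OO[\xi_1,\dots,\xi_n].$$
For $1\le j\le d$ let $P_j=\K[\xi_1,\dots,\xi_{j-1}]$, where polynomials are restricted to $P_j$ by setting the other variables equal to zero. Then $q_2,\dots,q_j$ is a system of parameters of $P_j$, and its resultant has valuation $j!\,\Omega_j$. Fix a monomial basis $G_j$ of $P_j/(q_2,\dots,q_j)$. For real $m\ge0$ set
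$$\mathcal P_j(m)=\Big\{q_2^{\beta_2}\cdots q_j^{\beta_j}g\ \Big|\ g\in G_j,\ \sum(i-1)\beta_i\le m\Big\}\subset P_j,\qquad W_j(m)=v(\wedge\mathcal P_j(m)).$$
Two simple facts will be used.
\begin{enumerate}[(a)]
\item Deleting members with coefficients in $\OO$ does not increase $v(\wedge\mathcal P)$. This follows from the Laplace expansion.
\item Suppose $\mathcal P=\bigsqcup_\gamma\xi^\gamma\mathcal P_\gamma$, where $\xi^\gamma$ runs over monomials in some of the variables, and let $\overline{\mathcal P}_\gamma$ be obtained by setting those variables to zero. Then $v(\wedge\mathcal P)\le\sum_\gamma v(\wedge\overline{\mathcal P}_\gamma)$, as one sees from a block triangular minor.
\end{enumerate}

\begin{lem}\label{lem-W}
We have $W_j(m)\le w_j\dfrac{m^j}{(j-1)!}+O(1+m^{j-1})$, where $\displaystyle w_j=\sum_{i=2}^j\frac i{i-1}(\Omega_i-\Omega_{i-1})$.
\end{lem}

\begin{proof}
We use induction on $j$, starting from $W_1=0$. Write $\xi=\xi_{j-1}$. The ring $Q=P_j/(q_2,\dots,q_{j-1})$ has dimension one, and both $q_j$ and $\xi$ are non-zero divisors in it. So it has the two homogeneous bases
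$$\{q_j^bg\mid b\ge0,\ g\in G_j\},\qquad\{\xi^bg\mid b\ge0,\ g\in G_{j-1}\}.$$
Let $M_k$ be the matrix expressing the first in terms of the second in degree $k$. For large $k$, the bases in degree $k+j$ are obtained from those in degree $k$ by multiplication by $q_j$ and $\xi^j$ respectively. Hence $\det M_{k+j}/\det M_k$ is the determinant of $q_j/\xi^j$ acting on $Q[\xi^{-1}]_0$. By the Poisson formula \cite[Chapter 3, Theorem 3.4]{CLO} this is $\pm\Res(q_2,\dots,q_j)/\Res(q_2,\dots,q_{j-1})^j$, with the resultants taken in $P_j$ and $P_{j-1}$. Thus
$$v(\det M_k)=k\,(j-1)!\,(\Omega_j-\Omega_{j-1})+O(1).$$

For $\beta=(\beta_2,\dots,\beta_{j-1})$ let
$$\mathcal N(m)=\Big\{(\beta,k)\ \Big|\ \sum(i-1)\beta_i+\frac{j-1}jk\le m\Big\}.$$
Let $\mathcal U$ consist of the products of $q^\beta$ with the elements of degree $k$ of the first basis, for $(\beta,k)\in\mathcal N(m)$. Define $\mathcal U'$ in the same way from the second basis. For $i<j$ we have $i-1<i(j-1)/j$. So $\mathcal N(m)$ is preserved when $\beta_i$ is raised by one and $k$ is lowered by $i$. It follows that $\mathcal U$ and $\mathcal U'$ span the same subspace of $P_j$, and that the transition matrix is block triangular with a diagonal block $M_k$ for each $(\beta,k)$. Comparison with an integral gives
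$$\sum_{(\beta,k)\in\mathcal N(m)}k=\frac{j}{j-1}\cdot\frac{m^j}{((j-1)!)^2}+O(1+m^{j-1}).$$
Therefore
$$v(\wedge\,\mathcal U)=v(\wedge\,\mathcal U')+\frac j{j-1}(\Omega_j-\Omega_{j-1})\frac{m^j}{(j-1)!}+O(1+m^{j-1}).$$
By (a), (b) and the induction hypothesis,
$$v(\wedge\,\mathcal U')\le\sum_{0\le b\le jm/(j-1)}W_{j-1}\Big(m-\frac{j-1}jb\Big)\le w_{j-1}\frac{m^j}{(j-1)!}+O(1+m^{j-1}).$$
Finally $\mathcal P_j(m-m_0)\subset\mathcal U$, where $m_0$ is the largest degree in $G_j$, and we conclude by (a).
\end{proof}

Next we construct a basis of $\K\otimes R_m$. Since $X$ is smooth, there is $\nu\in\OO^{n+2}$ with $\nu_0=0$ and $F_1(x;\nu)=1$. The vectors $x,\theta_1x,\dots,\theta_nx,\nu$ form a basis of $\K^{n+2}$ whose determinant has valuation $A$. Let $u_0=x_0,u_1,\dots,u_{n+1}$ be the dual linear forms. In these coordinates
$$F=\sum_{i=1}^du_0^{d-i}\phi_i(u_1,\dots,u_{n+1}),\qquad\phi_1=u_{n+1},\qquad\phi_i(\xi,0)=q_i(\xi).$$
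Put $y_j=\sum_{i\le j}u_0^{j-i}\phi_i$, so that $y_d=F$. The $n+2$ forms
$$h=(u_0,\ y_1,\dots,y_d,\ u_d,\dots,u_n)$$
are a system of parameters of $\K[x_0,\dots,x_{n+1}]$, with quotient $P_d/(q_2,\dots,q_d)$. So the products $h^\gamma g(u_1,\dots,u_{d-1})$, $g\in G_d$, are a basis of this polynomial ring. Those of degree $m$ in which $y_d$ does not occur give a basis $\mathcal B_m$ of $\K\otimes R_m$. Let $D'_m$ be its determinant with respect to a $\C$-basis of $R_m$.

\begin{lem}\label{lem-D}
$v(D'_m)=(\Omega_d-A)\dfrac{d\,m^{n+1}}{(n+1)!}+O(m^n)$.
\end{lem}

\begin{proof}
The degrees $e_i$ of the forms $h_i$ have product $d!$. In the coordinates $u$, the resultant of $h$ is $\pm\Res(q_2,\dots,q_d)$. So in the original coordinates it has valuation $d!\,(\Omega_d-A)$.

Let $D_m$ be the determinant of the basis $\{h^\gamma g\}$ in degree $m$, with respect to the monomials in $x_0,\dots,x_{n+1}$. For large $m$, the degree $m$ part of the Koszul complex of $h$ is exact. In monomial bases its determinant is the resultant, by Cayley's theorem \cite[Chapters 3 and 13]{GKZ}. In the bases $\{h^\gamma g\}$ the complex is defined and exact over $\mathbb Z$, so its determinant is $\pm1$. Hence all but finitely many coefficients of the series
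$$\prod_i(1-T^{e_i})\cdot\sum_mv(D_m)T^m$$
are equal to $d!\,(\Omega_d-A)$. Since $F$ has coefficients in $\C$, we have $v(D'_m)=v(D_m)-v(D_{m-d})$. Thus $\sum v(D'_m)T^m$ is the displayed series divided by the $n+1$ factors $1-T^{e_i}$ with $h_i\neq y_d$. These $e_i$ have product $(d-1)!$, and the formula follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-S}]
Setting $x_0=1$ maps $\K\otimes R_m$ into $\K\otimes\K$. There $u_i\in\mathcal I$ has leading form $\xi_i$ for $1\le i\le n$, and $u_{n+1}\in\mathcal I^2$. For $j<d$, the element $y_j=-\phi_{j+1}-\dots-\phi_d$ lies in $\mathcal I^{j+1}$ and has leading form $-q_{j+1}$. So up to sign the leading forms of $\mathcal B_m$ are
$$\xi_d^{\gamma_d}\cdots\xi_n^{\gamma_n}\,q_2^{\beta_2}\cdots q_d^{\beta_d}\,g,\qquad g\in G_d,\quad|\gamma|+\sum(i-1)\beta_i+\deg g\le m.$$
Let $\{f_s\}$ be any basis of $R_m$. By Lemma \ref{lem-wr}, (a), (b) and Lemma \ref{lem-W},
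$$\sum_sv(f_s)+v(D'_m)\le\sum_{|\gamma|\le m}W_d(m-|\gamma|)\le w_d\frac{d\,m^{n+1}}{(n+1)!}+O(m^n).$$
As $\dim R_m\sim dm^n/n!$, Lemma \ref{lem-D} gives $(n+1)S(v)\le A+w_d-\Omega_d$. Finally
$$w_d-\Omega_d=\sum_{i=2}^d\frac{\Omega_i-\Omega_{i-1}}{i-1}=\sum_{j=2}^d\pi_j\Omega_j.\qedhere$$
\end{proof}

\subsection{Estimates for the resultants}

Let $\Sigma_{j,k}\subset X$ be the set of points $x$ for which $\RR_j(x;\cdot)$ vanishes identically on some subspace $\Lambda\subset\T_x$ of codimension $k$. We have seen that $\Sigma_{j,0}$ is a proper closed subset for every $j\le d$. For $j<n/2$ much more is true.

\begin{lem}\label{lem-dim}
If $2(j+k)<n$, then $\Sigma_{j,k}$ lies in a closed subset of dimension at most $2(j+k)$.
\end{lem}

\begin{proof}
Let $x\in\Sigma_{j,k}$, with subspace $\Lambda$. Choose $\Lambda'\subset V$ of codimension $k$ such that $\Lambda'\cap\ker F_1(x;\cdot)$ is the preimage of $\Lambda$. All differentials below are taken in $\xi$. The set $\{F_1=\dots=F_j=0\}\cap\Lambda'$ has a component of codimension at most $j-1$ in $\Lambda'$. Along it the differentials $dF_i|_{\Lambda'}$ are linearly dependent. So
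$$\Big\{(\xi,[\lambda])\in\Lambda'\times\PP^{j-1}\ \Big|\ \sum_{i=1}^j\lambda_i\,dF_i(x;\xi)|_{\Lambda'}=0\Big\}$$
has a component of dimension at least $\dim\Lambda'-j+1$.

This component is invariant under $(\xi,\lambda_i)\mapsto(s\xi,s^{1-i}\lambda_i)$. Letting $s\to0$, we see that it contains a point $(0,[\lambda])$ where only one $\lambda_i$ is non-zero. Here $i\ge2$, because $F_1|_{\Lambda'}\ne0$. The fiber over this $[\lambda]$ is the cone $\{\xi\in\Lambda'\mid dF_i|_{\Lambda'}=0\}$, and it has dimension at least $\dim\Lambda'-2j+2$. Imposing $k$ more homogeneous equations of positive degree, we find that
\begin{equation}\label{eq-sing}
\{\xi\in V\mid dF_i(x;\xi)=0\}\quad\text{has codimension at most }2(j+k)\text{ in }V.
\end{equation}

On the other hand, $dF_i(x;\xi)=\binom{d-1}{i-1}dF(x)$ at $\xi=x$. Since $X$ is smooth, the cone $\{dF_i=0\}\subset V\times V$ meets the diagonal only at the origin. So its dimension is at most $\dim V$. Hence the closed set of $x$ that satisfy (\ref{eq-sing}) has dimension at most $2(j+k)$.
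\end{proof}

\begin{prop}\label{prop-Omega}
Let $2\le j\le d$ and $1\le c\le n$.
\begin{enumerate}[(1)]
\item If $\Sigma_{j,0}$ has codimension at least $c$, then $\Omega_j\le(E_j+d-1)\Theta_c+A$.
\item If $k\ge1$ and $c\le n-2(j+k)$, then
$$\Omega_j\le\Big(E_j+\frac{(j-1)(d-1)}k\Big)\Theta_c+(j-1)\bar a_k.$$
\end{enumerate}
\end{prop}

\begin{proof}
(1) Define $\Omega_j^0$ like $\Omega_j$, with $B_0$ in place of $B$. For any submodule $L\subset B_0$, the length of $L/(L\cap B)$ is at most $A$. So $\Omega_j\le\Omega^0_j+A$.

For constant vectors $\zeta_1,\dots,\zeta_j\in V$, consider the resultant of $F_1(x;\sum\xi_l\zeta_l),\dots,F_j(x;\sum\xi_l\zeta_l)$. It is a form in $x$ of degree $j!\,(E_j+d-1)$, and the common zero set in $X$ of these forms is $\Sigma_{j,0}$. At the generic point, a change of the $\zeta_l$ by $GL_j(\OO)$ makes $F_1(x;\zeta_l)=0$ for $l<j$. The resultant becomes $\pm F_1(x;\zeta_j)^{j!}\,\RR_j(x;\zeta_1,\dots,\zeta_{j-1})$, which has valuation at least $j!\,\Omega^0_j$. Hence $\Omega^0_j\le(E_j+d-1)\Theta_c$.

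(2) We use invariants of $SL_n$, which do not depend on the position of $B$ inside $B_0$. We do not know that $\RR_j$ is semistable, so we first combine it with auxiliary tensors.

\emph{Step 1: a semistable tensor.} Fix a rational number $\kappa>1/k$ and a large integer $M$. Contracting a product of $n-k+1$ elements of $V^*$ with $x$ gives a section of $\bigwedge^{n-k}\T^*(1)$. At a given point, such sections take every decomposable value. For $M$ such sections $\ell_1,\dots,\ell_M$ and a sufficiently divisible $N$, put
$$w=\RR_j^{\otimes N/((j-1)j!)}\otimes(\ell_1\otimes\dots\otimes\ell_M)^{\otimes N\kappa/M}.$$
This is a covariant tensor on $\T$ of order $Np$, where $p=1+\kappa(n-k)$. It takes values in $\OO_X\big(N(\frac{E_j}{j-1}+\kappa)\big)$.

Let $x\notin\Sigma_{j,k}$. We claim that $w(x)$ is $SL(\T_x)$-semistable for general $\ell_1,\dots,\ell_M$. Take a basis $e_1,\dots,e_n$ of $\T_x$ and weights $\alpha_1\ge\dots\ge\alpha_n$ with sum zero. For a tensor, let $\mathrm{wt}$ denote the least weight of a non-zero coefficient. By the Hilbert-Mumford criterion we must show that $\mathrm{wt}(w)\le0$. Put $\Lambda=\langle e_{k+1},\dots,e_n\rangle$ and $\sigma=\alpha_1+\dots+\alpha_k$. Then
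$$n\sigma=\sum_{i\le k<l}(\alpha_i-\alpha_l)\ge\alpha_1-\alpha_n.$$
Since $\RR_j$ is not zero on $\Lambda$,
$$\frac{\mathrm{wt}(\RR_j)}{(j-1)j!}\le\alpha_{k+1}\le\frac\sigma k.$$
If $\ell_s|_\Lambda\ne0$ then $\mathrm{wt}(\ell_s)=-\sigma$, and in any case $\mathrm{wt}(\ell_s)\le-\sigma+k(\alpha_1-\alpha_n)$. The Grassmannian of the subspaces $\Lambda$ has dimension at most $n^2$ and the $\ell_s$ are general, so at most $n^2$ of them vanish on any one $\Lambda$. Therefore
$$\frac{\mathrm{wt}(w)}N\le\Big(\frac1k-\kappa+\frac{\kappa kn^3}M\Big)\sigma.$$
For large $M$ this is non-positive, which proves the claim.

\emph{Step 2: the invariants.} By Step 1, some homogeneous $SL_n$-invariant polynomial, of degree $e>0$ say, is non-zero on $w(x)$. Its value on $w$ is a section $f$ of a line bundle on $X$, with $f(x)\ne0$. As $\det\T^*=\OO_X(d-2)$, the section $f$ is an element of $R$ of degree
$$Ne\Big(\frac{E_j}{j-1}+\kappa+\frac{p(d-2)}n\Big).$$
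Now evaluate at the generic point, in a basis of $B$. The coefficients of $\RR_j$ have valuation at least $j!\,\Omega_j$, because the residue field is infinite. Those of $\ell_s$ have valuation at least $a_{k+1}+\dots+a_n=A-k\bar a_k$. Passing from a basis of $B_0$ to a basis of $B$ raises the valuation of the invariant by $NepA/n$. Hence
$$\frac{v(f)}{Ne}\ge\frac{\Omega_j}{j-1}+\kappa(A-k\bar a_k)-\frac{pA}n.$$
By Lemma \ref{lem-dim}, finitely many such forms $f$ have common zero set of codimension at least $c$. Replacing them by powers of equal degree, we obtain
$$\frac{\Omega_j}{j-1}+\kappa(A-k\bar a_k)-\frac{pA}n\le\Big(\frac{E_j}{j-1}+\kappa+\frac{p(d-2)}n\Big)\Theta_c.$$
Let $\kappa\to1/k$. Then $p\to n/k$, and the inequality follows.
\end{proof}

\section{The stability threshold}\label{sec-stab}

It remains to combine Propositions \ref{prop-bezout}, \ref{prop-S} and \ref{prop-Omega}. In this section $C$ is an absolute constant that may change from line to line.

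If the $a_i$ are all equal, then $\bar a_k=A/n$, and $\Theta_c$ is at most about $A/n$ for large $c$. This leads to the main term
\begin{equation}\label{eq-mainterm}
\sum_{j=2}^d\pi_j(E_j+j-1)=\sum_{i=2}^d\frac d{i(i-1)}=d-1.
\end{equation}
If the $a_i$ are unequal, then $\bar a_k$ is larger, but the geometric mean in Proposition \ref{prop-bezout} is smaller. The next result shows that the second effect almost compensates for the first.

\begin{prop}\label{prop-head}
For $3\le d\le n+1$, and $\epsilon$ as in (\ref{eq-delta}) with a suitable absolute constant,
$$\sum_{2\le j\le\min(d,n/3)}\pi_j\Omega_j\le(d-1+\epsilon)\frac An.$$
\end{prop}

\begin{proof}
Divide the numbers $a_i$, $\Theta_c$, $\Omega_j$ and $A$ by $A/n$, so that $\sum a_i=n$.

Suppose first that $d$ is bounded by an absolute constant. It then suffices to show that $\Omega_j\le C$. For large $n$ this follows from Proposition \ref{prop-Omega}(2) with $k=\lfloor n/24\rfloor$ and $c=\lfloor n/4\rfloor$, together with $\Theta_c\le d^{1/c}n/c$. For bounded $n$ it follows from Proposition \ref{prop-Omega}(1) with $c=1$. So we may assume that $d$, and hence $n$, is large.

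Define the convex function $\psi$ by $\psi(a)=a-1-\log a$ for $a\ge1$ and $\psi(a)=0$ for $a\le1$. Put
$$\Psi=\sum_i\psi(a_i),\qquad\tau=\Psi/n\in[0,1].$$
Adding the inequalities $\log a_i\le a_i-1-\psi(a_i)$ for $i\le c$ and $0\le a_i-\psi(a_i)$ for $i>c$ gives
\begin{equation}\label{eq-gm}
a_1\cdots a_c\le e^{\,n-c-\Psi}.
\end{equation}
By convexity $\psi(\bar a_k)\le\Psi/k$. Since $\psi(a)\ge(a-1)^2/(2a)$ for $a\ge1$, this yields
\begin{equation}\label{eq-top}
0\le t_k:=\bar a_k-1\le\sqrt{2\Psi/k}+2\Psi/k.
\end{equation}

Fix $j\le\min(d,n/3)$ and put
$$\rho=\frac{j-1}{E_j},\qquad\omega=\frac{\Omega_j-(j-1)}{E_j}.$$
The terms of $E_j$ decrease, so $\rho\le(d-1)/E_d$. This tends to zero as $d\to\infty$, so we may assume $\rho\le1/150$. We claim that
\begin{equation}\label{eq-omega}
\omega\le1-\frac\tau4+C\Big(\rho\sqrt\tau+\frac{j+\log d+\rho d\log n}n\Big).
\end{equation}
We may assume $\omega\ge3/4$. Let $k_0=\lfloor\Psi/24\rfloor+1$ and $c=n-2j-2k_0$, so that $c\ge n/5$. For $1\le i\le c$ let $k(i)=\lfloor(n-2j-i)/2\rfloor$. Then $k_0\le k(i)\le n$, and each value is taken at most twice. By Proposition \ref{prop-Omega}(2),
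$$\omega-\rho\,t_{k(i)}\le\Big(1+\frac{\rho d}{k(i)}\Big)\Theta_i.$$
By (\ref{eq-top}) we have $t_{k(i)}\le55$, so $\rho\,t_{k(i)}\le\omega/2$. The left side is therefore at least $\omega\,e^{-3\rho t_{k(i)}}$. Multiplying over $i$ and using Proposition \ref{prop-bezout} and (\ref{eq-gm}), we get
$$c\log\omega\le6\rho\sum_{k=k_0}^nt_k+2\sum_{k=1}^n\log\Big(1+\frac{\rho d}k\Big)+\log d+2j+2-\frac{11}{12}\Psi.$$
By (\ref{eq-top}) the first sum is at most $Cn(\sqrt\tau+\tau\log(24/\tau))\le Cn\sqrt\tau$. The second sum is at most $C\min(n,\rho d\log n)$. Hence $\log\omega\le-\frac{11}{12}\tau+Y$, where
$$Y=C\Big(\rho\sqrt\tau+\frac{j+\log d+\min(n,\rho d\log n)}n\Big)$$
is bounded by an absolute constant. Since $e^{-11\tau/12}\le1-\tau/4$ and $e^Y\le1+CY$, this proves (\ref{eq-omega}).

We can rewrite (\ref{eq-omega}) as
$$\Omega_j\le E_j+j-1-\frac\tau4E_j+C(j-1)\Big(\sqrt\tau+\frac{d\log n}n\Big)+CE_j\frac{j+\log d}n.$$
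Multiply by $\pi_j$ and sum. We use (\ref{eq-mainterm}), together with
$$\pi_2E_2=\frac{d-2}4,\qquad\sum_j\pi_j(j-1)\le1+\log d,\qquad E_j\le d\log d.$$
The sum is then at most
$$d-1-\frac{d-2}{16}\tau+C\sqrt\tau\log d+C\frac{d(\log n)^2}n.$$
The two terms involving $\tau$ add up to at most $C(\log d)^2/d$.
\end{proof}

The indices $j>n/3$ have total weight $\sum\pi_j\le C/n$, and $E_j+d-1\le Cn\log n$. So Propositions \ref{prop-S}, \ref{prop-head} and \ref{prop-Omega}(1) give the following. If $\Sigma_{j,0}$ has codimension at least $c$ for all $j\le d$, then
\begin{equation}\label{eq-tail}
(n+1)\frac{S(v)}{A(v)}\le1+\frac{d-1}n+C\frac{(\log n)^2}n+C\log n\,\frac{\Theta_c}{A(v)}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-delta}]
If $d\le n/3$, Propositions \ref{prop-S} and \ref{prop-head} give $(n+1)S(v)\le(n+d-1+\epsilon)A(v)/n$ for every $v$. This is (\ref{eq-delta}).

For the second statement we use Cheltsov's bound \cite{Ch} (see also \cite[Example 1.3]{CS}). It says that on a smooth Fano hypersurface the pair $(X,\frac n{n+1}D)$ is log canonical for every effective $\mathbb Q$-divisor $D\sim_{\mathbb Q}H$. In particular $\Theta_1\le2A(v)$. Then (\ref{eq-tail}) with $c=1$ gives $(n+1)S(v)\le C\log n\cdot A(v)$.
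\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main} and Corollary \ref{cor-ricci}]
Write $C_0$ for the constant in Theorem \ref{thm-main}, which we take large. Case (2) is immediate from Theorem \ref{thm-delta}.

If $d\le n/3$, then (\ref{eq-delta}) and (\ref{eq-margin}) give
$$\frac r{\delta(X,H)}\le1+\frac{r\epsilon-(d-1)(d-2)}{n(n+1)},\qquad r\epsilon\le C\frac{n(\log d)^2}d+Cd(\log n)^2.$$
The numerator is always at most $Cn$, which proves Corollary \ref{cor-ricci}. If $d\ge C_0n^{1/3}(\log n)^{2/3}$, then $r\epsilon\le Cd^2/C_0$. So the numerator is negative and $X$ is K-stable.

Finally suppose that $n/3<d\le n/2-C_0\log n$. By Lemma \ref{lem-dim} we may use (\ref{eq-tail}) with $c=n-2d\ge2C_0\log n$. Proposition \ref{prop-bezout} gives $\Theta_c\le3A(v)/c$. So for every $v$,
$$(n+1)\frac{S(v)}{A(v)}\le1+\frac{d-1}n+C\frac{(\log n)^2}n+\frac C{C_0}.$$
On the other hand,
$$\frac{n+1}r=1+\frac{d-1}n+\frac{(d-1)(d-2)}{nr},$$
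and the last term is at least $1/10$ for large $n$. The range of $d$ is empty unless $n$ is large in terms of $C_0$. Hence $\delta(X,H)>r$ once $C_0$ is large. The K\"ahler-Einstein metric is given by \cite{CDS} or \cite{CSW}.
\end{proof}

We close with some comments on the degrees that are not covered.

\begin{enumerate}[(1)]
\item The upper bound on $d$ in Theorem \ref{thm-main}(1) enters only through Lemma \ref{lem-dim}. We have $\Sigma_{j,0}\subset\Sigma_{d,0}$, and $\Sigma_{d,0}$ is the set of points through which the lines of $X$ form a family of dimension greater than $n-d$. So the last paragraph of the proof shows that, for large $n$, a smooth hypersurface with $n/3<d\le n+1$ is K-stable whenever this set has codimension at least $2C_0\log n$. We do not know whether this always holds. The same threshold $d\approx n/2$ appears in the work of Beheshti-Riedl \cite{BR} on the Debarre-de Jong conjecture.

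\item The lower bound on $d$ comes from the term $(\log d)^2/d$ in $\epsilon$. This term arises when the numbers $a_i$ differ from their mean by a relative amount of about $(\log d)/d$. Proposition \ref{prop-S} itself has no error term and holds in every Fano degree.
\end{enumerate}

By (\ref{eq-margin}), a positive answer to the following question would give the conjecture in full.

\begin{prob}
Does every smooth Fano hypersurface satisfy $\delta(X,H)\ge n(n+1)/(n+d-1)$?
\end{prob}

\begin{thebibliography}{99}
\small
\bibitem{AZ1} H. Abban, Z. Zhuang, \emph{K-stability of Fano varieties via admissible flags}, Forum Math. Pi 10 (2022).
\bibitem{AZ2} H. Abban, Z. Zhuang, \emph{Seshadri constants and K-stability of Fano manifolds}, Duke Math. J. 172 (2023).
\bibitem{AH} T. Ananyan, M. Hochster, \emph{Small subalgebras of polynomial rings and Stillman's conjecture}, J. Amer. Math. Soc. 33 (2020).
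\bibitem{AGP} C. Arezzo, A. Ghigi, G. P. Pirola, \emph{Symmetries, quotients and K\"ahler-Einstein metrics}, J. Reine Angew. Math. 591 (2006).
\bibitem{BR} R. Beheshti, E. Riedl, \emph{Linear subspaces of hypersurfaces}, Duke Math. J. 170 (2021).
\bibitem{BBJ} R. Berman, S. Boucksom, M. Jonsson, \emph{A variational approach to the Yau-Tian-Donaldson conjecture}, J. Amer. Math. Soc. 34 (2021).
\bibitem{BJ} H. Blum, M. Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. 365 (2020).
\bibitem{Ch} I. Cheltsov, \emph{Log canonical thresholds on hypersurfaces}, Sb. Math. 192 (2001).
\bibitem{CRZ} I. Cheltsov, Y. Rubinstein, K. Zhang, \emph{Basis log canonical thresholds, local intersection estimates, and asymptotically log del Pezzo surfaces}, Selecta Math. 25 (2019).
\bibitem{CS} I. Cheltsov, C. Shramov, \emph{Log canonical thresholds of smooth Fano threefolds}, Russian Math. Surveys 63 (2008).
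\bibitem{CDS} X. Chen, S. Donaldson, S. Sun, \emph{K\"ahler-Einstein metrics on Fano manifolds I, II, III}, J. Amer. Math. Soc. 28 (2015).
\bibitem{CSW} X. Chen, S. Sun, B. Wang, \emph{K\"ahler-Ricci flow, K\"ahler-Einstein metric, and K-stability}, Geom. Topol. 22 (2018).
\bibitem{CLO} D. Cox, J. Little, D. O'Shea, \emph{Using algebraic geometry}, 2nd ed., Springer, 2005.
\bibitem{dFEM} T. de Fernex, L. Ein, M. Musta\c t\u a, \emph{Multiplicities and log canonical threshold}, J. Algebraic Geom. 13 (2004).
\bibitem{Do} S. Donaldson, \emph{Algebraic families of constant scalar curvature K\"ahler metrics}, Surv. Differ. Geom. 19 (2015).
\bibitem{Fu} K. Fujita, \emph{K-stability of Fano manifolds with not small alpha invariants}, J. Inst. Math. Jussieu 18 (2019).
\bibitem{FO} K. Fujita, Y. Odaka, \emph{On the K-stability of Fano varieties and anticanonical divisors}, Tohoku Math. J. 70 (2018).
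\bibitem{GKZ} I. Gelfand, M. Kapranov, A. Zelevinsky, \emph{Discriminants, resultants, and multidimensional determinants}, Birkh\"auser, 1994.
\bibitem{HMP} J. Harris, B. Mazur, R. Pandharipande, \emph{Hypersurfaces of low degree}, Duke Math. J. 95 (1998).
\bibitem{Ko} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.
\bibitem{LiuXu} K. Liu, H. Xu, \emph{K\"ahler-Einstein metrics on quartic hypersurfaces}, arXiv:2611.38927.
\bibitem{Liu} Y. Liu, \emph{K-stability of cubic fourfolds}, J. Reine Angew. Math. 786 (2022).
\bibitem{LX} Y. Liu, C. Xu, \emph{K-stability of cubic threefolds}, Duke Math. J. 168 (2019).
\bibitem{Od} Y. Odaka, \emph{On the moduli of K\"ahler-Einstein Fano manifolds}, Proceedings of the Kinosaki algebraic geometry symposium, 2013.
\bibitem{Pu} A. Pukhlikov, \emph{Birational automorphisms of Fano hypersurfaces}, Invent. Math. 134 (1998).
\bibitem{SS} C. Spotti, S. Sun, \emph{Explicit Gromov-Hausdorff compactifications of moduli spaces of K\"ahler-Einstein Fano manifolds}, Pure Appl. Math. Q. 13 (2017).
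\bibitem{Te} M. Temkin, \emph{Metrization of differential pluriforms on Berkovich analytic spaces}, in Nonarchimedean and tropical geometry, Springer, 2016.
\bibitem{Ti00} G. Tian, \emph{Canonical metrics in K\"ahler geometry}, Birkh\"auser, 2000.
\bibitem{Ti15} G. Tian, \emph{K-stability and K\"ahler-Einstein metrics}, Comm. Pure Appl. Math. 68 (2015).
\bibitem{Xu} C. Xu, \emph{K-stability of Fano varieties: an algebro-geometric approach}, EMS Surv. Math. Sci. 8 (2021).
\end{thebibliography}

\end{document}
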